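\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\id}{\mathbf{I}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\hf}{\widehat{f}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\CP}{C_{\mathrm{P}}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
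\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diam}{diam}

\title{ReSQueing Volume Computation:\\ Sampling Convex Bodies in Nearly Linear Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many rounds of parallel membership queries are needed to sample from a convex body and to
estimate its volume. We use the Reweighted Stochastic Query (ReSQue) estimator, which \cite{CJJ23}
designed for convex optimization, to simulate a whole Langevin trajectory at once. We combine this with a
rounding scheme that passes through only polylogarithmically many distributions. For an arbitrary convex
body in $\R^d$, with no warm start or prior rounding, this gives the following.
\begin{enumerate}
\item An approximately uniform point can be produced in $\tO(d)$ rounds, with polynomially many queries
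and polynomial work.
\item Within the same bounds, one can estimate the volume to any inverse-polynomial relative error, and
put the body in near-isotropic position.
\end{enumerate}
These tasks therefore take no more rounds, up to polylogarithmic factors, than cutting plane methods use
for optimization. Known annealing algorithms run about $\sqrt d$ random walks one after another, and to
our knowledge no depth bound below $d^{3/2}$ follows from earlier work.
\end{abstract}

\tableofcontents

\section{Introduction}

Sampling from a convex body and estimating its volume are basic problems in high-dimensional computation.
They underlie algorithms for integration, approximate counting, Bayesian inference, and private data
analysis. They have also motivated much of the modern theory of isoperimetry and of geometric random
walks.

Dyer, Frieze, and Kannan \cite{DFK91} gave the first polynomial-time algorithm for both problems. A long
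line of work has since lowered the cost of volume estimation in $\R^d$ to $\tO(d^3)$ membership queries
\cite{LV06,CV18,JLLV21,LPST26}. These algorithms are sequential in two ways. Each step of a random walk
waits for the previous step. Each walk also waits for a warm start, which is supplied by a walk on a
nearby distribution.

Optimization over a convex body is better understood in this respect. Cutting plane methods finish in
$\tO(d)$ iterations, and the membership queries that find one cut can be batched \cite{LSV18}. This leaves
a natural question.
\begin{center}
\emph{Can sampling and volume estimation also be done in $\tO(d)$ rounds of polynomially many queries?}
\end{center}

We answer this question affirmatively. Our starting point is an observation of Carmon, Jambulapati, Jin,
Lee, Liu, Sidford, and Tian \cite{CJJ23}. One batch of queries at Gaussian perturbations of a point can be
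reweighted to estimate the gradient of a Gaussian convolution anywhere in a small ball. They place one
such ball around the iterate of an optimization method. We place a ball around every point of a diffusion
path, and move the entire path in each round.

\paragraph{Paper organization.}
Section~\ref{ssec:results} states the problem and our results. Sections~\ref{ssec:related},
\ref{ssec:approach}, and~\ref{ssec:notation} cover related work, our approach, and notation.
Section~\ref{sec:framework} collects the estimator and the inequalities we use.
Section~\ref{sec:langevin} gives the parallel simulation of Langevin dynamics, and
Section~\ref{sec:sampling} uses it to prove the main theorems.

\subsection{Parallel sampling and volume estimation}\label{ssec:results}

\begin{problem}\label{prob:main}
Let $d,R\ge2$, and let $K\subset\R^d$ be a convex body with $\ball(1)\subseteq K\subseteq\ball(R)$. We are
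given $R$, an accuracy $\eps\in(0,\frac12)$, and an oracle that decides whether a point lies in $K$. The
\emph{sampling} task is to output a point whose law is within total variation $\eps$ of the uniform
distribution on $K$. The \emph{volume} task is to output a number in $(1\pm\eps)\vol(K)$.
\end{problem}

We use the parallel oracle model of \cite{Nem94,BJL19}. An algorithm submits queries in batches, and each
batch may depend on the answers to earlier ones. Its \emph{query depth} is the number of batches. Its
\emph{work} counts real arithmetic operations, including Gaussian draws and eigendecompositions at
polynomial cost.

Table~\ref{tab:compare} lists the prior bounds. Those papers count total queries and do not state depth
bounds, so we add our own informal count of how far they could be parallelized. The sampler of
\cite{LPST26} uses $\tO(d^2)$ queries from a warm start in a rounded body, and batching the queries for
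each reflection should bring this to about $d$ rounds. Annealing schedules have about $\sqrt d$ stages.
The resulting depth is $d^{3/2}$, even if every stage were rounded at no cost.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ccccc}
\toprule
Method & task & input body & \# queries & query depth\\
\midrule
\cite{LV06} & sampling, volume & arbitrary & $d^4$ & not analyzed\\
\cite{JLLV21} & sampling, volume & arbitrary & $d^{3.5}$ & not analyzed\\
\cite{KV26} & sampling & rounded & $d^{2.5}$ & not analyzed\\
\cite{LPST26} & sampling, volume & arbitrary & $d^3$ & not analyzed ($d^{1.5}$ at best, see text)\\
\midrule
Theorems~\ref{thm:sampling}, \ref{thm:volume} & sampling, volume & arbitrary & $\poly(d)$ & $d$\\
\bottomrule
\end{tabular}
\caption{\textbf{Comparison of results for Problem~\ref{prob:main}.} Here $\eps$ is constant, no warm
start is given, and polylogarithmic factors in $d$ and $R$ are omitted.}
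\label{tab:compare}
\end{table}

\paragraph{Our results.}
Theorems~\ref{thm:sampling} and~\ref{thm:volume} solve both tasks of Problem~\ref{prob:main} with query
depth
\begin{equation}\label{eq:depth}
d\log R\cdot\log^{O(1)}\Big(\frac{d\log R}{\eps}\Big),
\end{equation}
using $\poly(d,\log R,\eps^{-1})$ queries and work. Theorem~\ref{thm:volume} also gives near-isotropic
rounding in nearly linear depth.

We do not prove that \eqref{eq:depth} is optimal. The lower bound known for the easier task of convex
optimization is $\widetilde\Omega(\sqrt d)$ \cite{BJL19}, and we leave open whether sampling is possible in
sublinear depth. We also make no attempt to optimize the polynomial query count. As in \cite{BJL19}, our
depth bound counts rounds of oracle access, and does not bound the depth of the computation between rounds.

\subsection{Related work}\label{ssec:related}

\paragraph{Sampling, rounding, and volume.}
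Growing a body through its intersections with balls goes back to \cite{DFK91}. Alternating between
sampling and changes of coordinates is also standard \cite{LV06,JLLV21,LPST26}. The closest scheme to ours
is that of \cite{LPST26}, which takes logarithmically many outer cooling steps. It still builds a fresh
warm start, at a cost of $\tO(d^{5/2})$ queries or more, for each batch of samples. Nearly quadratic lower
bounds on the total number of queries for sampling appear in \cite{Vem26}.

\paragraph{Parallel optimization.}
Gaussian convolution was used to reduce query depth in \cite{DBW12,BJL19}. The latter work approximates
the gradient of the convolution throughout a ball in one round. ReSQue \cite{CJJ23} does so by importance
reweighting, which is the form we use. These papers do not consider sampling or integration.

\paragraph{Parallel sampling.}
Picard iteration parallelizes Langevin dynamics across time \cite{SL19,ACV24}. It gives polylogarithmic
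depth for smooth, well-conditioned targets, but the smoothed convex bodies that arise here have condition
number about $d^2$. Depth lower bounds have been studied for smooth targets \cite{Dog26}, for
superpolynomially small error \cite{ZWS24}, and for approximate score oracles \cite{KW26}.

\paragraph{Convex geometry.}
We rely on Klartag's logarithmic bound for the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{Kla23},
and on the Gaussian comparison theorem of Bizeul and Klartag \cite{BK25}. The recent proof of the KLS
conjecture (see \cite{BKL26}) would only affect our logarithmic factors.

\subsection{Our approach}\label{ssec:approach}

We omit polylogarithmic factors in this overview. Let $\pi$ be the uniform distribution on $K$. We replace
the indicator of $K$ by a convex penalty $f$. In suitable coordinates, convolving $f$ with a Gaussian of
radius $\eta$ raises it by at most $d\eta$, and the result $\hf_\eta$ is $\frac d\eta$-smooth. Running
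Langevin dynamics on $\hf_\eta$ for time $T$ therefore takes about $\frac{Td}{\eta}$ sequential gradient
steps.

\paragraph{ReSQue along a trajectory.}
Fix the Brownian motion. By convexity, the trajectories for $\hf_{2\eta}$ and $\hf_\eta$ stay within
distance $\sqrt{Td\eta}$ at all times. We deform the first into the second by anchoring, in the style of
Halpern \cite{Hal67}, so that no point of the path moves by more than $\eta$ per step. With ReSQue each
step costs one round. The depth is thus $\sqrt{Td/\eta}$, the square root of the sequential count.

\paragraph{Rounding without warm starts.}
Suppose we can sample a near-isotropic log-concave $\mu$ at Wasserstein distance $D\lesssim d$ from $\pi$.
This is much weaker than a warm start, since $\mu$ may put almost no mass on $K$. We aim only to halve
$D$, in new coordinates. For this we can tolerate an error of order $D$ in relative entropy, so we may
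take $\eta\approx\frac Dd$. Langevin dynamics is a convex gradient flow \cite{JKO98,AGS08,DMM19} with error
$\frac{D^2}{T}$ at time $T$, so $T\approx D$ suffices. The two effects cancel, and
\[
\text{depth per phase}\approx\sqrt{\frac{Td}{\eta}}\approx d\qquad\text{for every }D .
\]

\paragraph{A penalty on large second moments.}
To continue, the next distribution must again be log-concave. We use log-concavity to turn relative
entropy into distance, and to show that the new coordinates are suitable for smoothing. The law of the
diffusion at time $T$ need not be log-concave, and reaching equilibrium can take time $D^2$. Adding
$\frac{\|x\|^2}{2T}$ to the potential would speed up convergence, but for small $D$ it distorts the target
too much. We instead penalize only the large eigenvalues of the second moment matrix. The minimizer of
the penalized free energy is log-concave and close enough to $\pi$, and polylogarithmically many runs of
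length $T$ converge to it. The iteration is a forward--backward splitting over distributions, in the
spirit of \cite{SKL20}.

\subsection{Notation}\label{ssec:notation}

We write $\|\cdot\|$ for the Euclidean norm, $\ball(r)$ for the centered ball of radius $r$, and
$t_+=\max(t,0)$. The operator and Frobenius norms are $\|\cdot\|_{\rm op}$ and $\|\cdot\|_{\rm F}$. Scalar
functions act on symmetric matrices through their eigenvalues. For $c$ in the interior of $K$, the
\emph{gauge} $\|v\|_{K-c}=\inf\{t>0: c+v/t\in K\}$ is nonnegative, convex, and positively homogeneous. It
need not be even. All constants hidden in $O$, $\Omega$, and $\poly$ are universal.

\paragraph{Convolutions.}
Let $\gamma_\rho$ be the density of $\Nor(0,\rho^2\id)$, and let $G\sim\Nor(0,\id)$. We set
$\hf_\rho(x)=\E f(x+\rho G)$. If $f$ is convex and $L$-Lipschitz, then so is $\hf_\rho$. Moreover
$\hf_\rho\ge f$, it is nondecreasing in $\rho$, and its gradient is $\frac L\rho$-Lipschitz (see
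\cite{DBW12,BJL19}).

\paragraph{Probability.}
We identify distributions with their densities. We write $\KL$ for relative entropy, $W_2$ for the
quadratic Wasserstein distance, and $M(\sigma)=\E_{X\sim\sigma}XX^\top$. The Poincar\'e constant
$\CP(\sigma)$ is the least $A$ such that $\Var_\sigma g\le A\,\E_\sigma\|\nabla g\|^2$ for all locally
Lipschitz $g$.

\section{Framework}\label{sec:framework}

\subsection{ReSQue estimators from function values}

Membership queries give us function values, so we use a zeroth-order variant of the estimator in
\cite{CJJ23}.

\begin{definition}[ReSQue estimator]\label{def:resque}
Given a center $\bar x$ and a radius $\rho$, draw $\xi\sim\Nor(0,\rho^2\id)$, and query $f$ at $\bar x$
and $\bar x+\xi$. For $x=\bar x+v$, define
\[
\widetilde\nabla_{\bar x}\hf_\rho(x)=\frac{\gamma_\rho(\xi-v)}{\gamma_\rho(\xi)}\cdot
\frac{\xi-v}{\rho^2}\cdot\big(f(\bar x+\xi)-f(\bar x)\big).
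\]
\end{definition}

The queries are made before $x$ is chosen.

\begin{lemma}\label{lem:resque}
Let $f$ be $L$-Lipschitz and $\|x-\bar x\|\le\rho$. Then $\widetilde\nabla_{\bar x}\hf_\rho(x)$ has mean
$\nabla\hf_\rho(x)$ and second moment $O(d^2L^2)$. Perturbing the values of $f$ by at most $s$ changes the
estimator by at most $2s\sqrt d/\rho$ in expected norm.
\end{lemma}

\begin{proof}
Substituting $u=\xi-v$, the mean is
$\int\gamma_\rho(u)\frac{u}{\rho^2}(f(x+u)-f(\bar x))\,\dd u=\nabla\hf_\rho(x)$. The same substitution
gives the last claim. The density ratio has fourth moment $\exp(6\|v\|^2/\rho^2)\le e^6$. The product of
the other two factors has norm at most $L\|\xi\|(\|\xi\|+\rho)/\rho^2$, whose fourth moment is
$O(d^4L^4)$. Cauchy--Schwarz bounds the second moment.
\end{proof}

\subsection{Log-concave distributions and transport}

We first state the published results that we use.

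\begin{fact}[\cite{Kla23}]\label{fact:kls}
There is $1\le\psi=O(\sqrt{\log d})$ such that every log-concave $\nu$ in dimension at most $d$ has
$\CP(\nu)\le\psi^2\|\Cov(\nu)\|_{\rm op}$.
\end{fact}

\begin{fact}[Theorem 1.5, \cite{BK25}]\label{fact:gauge}
There is $1\le\chi=O(\log d)$ with the following property. If $X\in\R^d$ is log-concave with mean $u$ and
covariance $\Sigma$, then every gauge $g$ satisfies $\E g(\Sigma^{1/2}G)\le\chi\,\E g(X-u)$.
\end{fact}

\begin{fact}[\cite{Bor74,KLS95}]\label{fact:borell}
If $X$ is log-concave and $g$ is a seminorm, then $\Pr[g(X)>t\,\E g(X)]\le2e^{-\Omega(t)}$. If $\pi$ is
uniform on a convex body $K\subset\R^d$, then $\diam(K)\le2(d+1)\|\Cov(\pi)\|_{\rm op}^{1/2}$.
\end{fact}

\begin{fact}[Section 5 of \cite{BGL01}; \cite{OV00}]\label{fact:transport}
Let $\mu,\nu$ be distributions on Euclidean space.
\begin{enumerate}
\item If $\CP(\nu)\le a^2$, then some coupling $(X,Y)$ of $\mu$ and $\nu$ satisfies
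\[\E\min\Big(\frac{\|X-Y\|^2}{a^2},\frac{\|X-Y\|}{a}\Big)\le C_0\,\KL(\mu\|\nu),\]
where $C_0$ is a universal constant.
\item If $-\log\nu$ is $m$-strongly convex, then
$W_2^2(\mu,\nu)\le\frac2m\KL(\mu\|\nu)\le\frac1{m^2}\E_\mu\|\nabla\log\frac\mu\nu\|^2$.
\end{enumerate}
\end{fact}

\begin{fact}[Chapter 11 of \cite{AGS08}; Chapter 4 of \cite{BGL14}]\label{fact:langevin}
Let $V$ be smooth and convex, with Lipschitz gradient and $\int e^{-V}<\infty$. Let $\mu_t$ be the law of
the Langevin diffusion $\dd X_t=-\nabla V(X_t)\dd t+\sqrt2\,\dd B_t$, and let
$\mathcal G(\sigma)=\E_\sigma V+\int\sigma\log\sigma$. For $t>0$ and $\mu_0,\sigma$ with finite second
moments,
\[
\mathcal G(\mu_t)\le\mathcal G(\sigma)+\frac{W_2^2(\mu_0,\sigma)-W_2^2(\mu_t,\sigma)}{2t},
\qquad \CP(\mu_t)\le\CP(\mu_0)+2t .
\]
\end{fact}

We need two transport inequalities derived from these facts. The first converts relative entropy into
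distance at the end of a phase.

\begin{lemma}\label{lem:lc}
Let $\mu,\nu$ be log-concave, with $\Cov(\nu)\preceq4\id$ and $\KL(\mu\|\nu)\le k$. Then
$W_2(\mu,\nu)=O(\psi\sqrt k+\psi^2k)$.
\end{lemma}

The second drives convergence within a phase. It applies to a target that is strongly log-concave in some
directions and has bounded second moments in the others.

\begin{lemma}\label{lem:growth}
Let $\nu\propto\exp(-U(x)-\frac12x^\top\Lambda x)$, where $U$ is smooth and convex and $\Lambda\succeq0$.
Suppose that $T>0$ and an orthogonal projection $\Pi$ satisfy
\[
\Lambda+\tfrac1T\Pi\succeq\tfrac1{4T}\id,\qquad \Pi M(\nu)\Pi\preceq100\id .
\]
If $\mu$ has a positive density, $\CP(\mu)\le b^2$, and $\KL(\mu\|\nu)\le k$, then
$W_2^2(\mu,\nu)=O\big((T+\psi^2+\psi b+\psi^2k)\,k\big)$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:facts}.

\section{Parallel Langevin simulation}\label{sec:langevin}

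\subsection{Preliminaries}

In this section $f:\R^d\to\R$ is convex and $L$-Lipschitz, and for some $\omega>0$,
\begin{equation}\label{eq:omega}
\hf_\rho\le f+\omega\rho\quad\text{pointwise, for all }\rho>0 .
\end{equation}
We are given a matrix $0\preceq\Lambda\preceq\id$, a point $x_0$, and parameters $\eta,\tau>0$ and
$\zeta\in(0,1)$. We wish to approximate $X_\tau$, where
\begin{equation}\label{eq:sde}
\dd X_t=-\big(\nabla\hf_\eta(X_t)+\Lambda X_t\big)\dd t+\sqrt2\,\dd B_t,\qquad X_0=x_0 .
\end{equation}
Let $Q$ be an upper bound on $d,L,\omega^{\pm1},\eta^{\pm1},\tau,\|x_0\|$, and $\zeta^{-1}$.

\begin{proposition}[Parallel simulation]\label{prop:sim}
Algorithm~\ref{alg:sim} uses
\[
O\Big(\Big(1+\sqrt{\tau\omega/\eta}\Big)\log^2Q\Big)
\]
rounds of evaluations of $f$, each to additive accuracy $1/\poly(Q)$. It uses $\poly(Q)$ evaluations and
work. With probability at least $1-\zeta$, its output is within distance $\zeta$ of $X_\tau$, and all
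queried points have norm at most $\poly(Q)$.
\end{proposition}

Let $m$ be an integer that is a sufficiently large polynomial in $Q$, and let $h=\tau/m$. In particular
$h(1+L/\eta)\le1$ and $8hL^2\le\omega\eta$. For $\rho\ge\eta$ and $0\le i<m$, define the Euler maps
\[
\Gamma^\rho_i(x)=x-h\big(\nabla\hf_\rho(x)+\Lambda x\big)+\sqrt2\,(B_{(i+1)h}-B_{ih}).
\]
Each is a translate of a short gradient step on a smooth convex function, and so is nonexpansive. Let
$x^\rho$ be the path with $x^\rho_0=x_0$ and $x^\rho_{i+1}=\Gamma^\rho_i(x^\rho_i)$. For paths we write
$\|x-y\|_\infty=\max_i\|x_i-y_i\|$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\mathsf{Simulate}(f,\Lambda,\eta,\tau,\zeta,x_0)$}\label{alg:sim}
Draw the Brownian increments, and set $\zeta'\gets\frac14\min(\zeta,\eta)$\;
$y\gets$ the Euler path from $x_0$ with the term $\nabla\hf_\rho$ omitted\;
$J\gets$ the least integer $J\ge0$ with $2^J\eta\ge\tau L$\;
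\For{$\rho=2^J\eta,\,2^{J-1}\eta,\dots,\eta$}{
  $z\gets y$,\quad $r\gets\rho+\sqrt{5\tau\omega\rho}$,\quad $\alpha\gets1$\;
  \While{$\alpha>\zeta'/(mr)$}{
    $\bar y\gets y$,\quad $\alpha\gets(1-\frac{\rho}{4r})\alpha$\;
    In one round, make the queries for $\poly(Q)$ fresh ReSQue estimators at every $\bar y_i$\;
    \For{$i=0,\dots,m-1$}{
      $y_{i+1}\gets(1-\alpha)\Gamma^\rho_i(y_i)+\alpha z_{i+1}$, with $\nabla\hf_\rho(y_i)$ replaced by
      the average of the estimators centered at $\bar y_i$\;
    }
  }
}
\Return $y_m$\;
\end{algorithm}

\subsection{Proof of Proposition~\ref{prop:sim}}

We first show that halving the radius does not move the path far.

\begin{lemma}\label{lem:close}
For all $\rho\ge\eta$, we have $\|x^\rho-x^{2\rho}\|_\infty^2\le5\tau\omega\rho$.
\end{lemma}

\begin{proof}
Fix $i$. Write $x=x_i^\rho$, $x'=x_i^{2\rho}$, $v=x-x'$, and
$g=\nabla\hf_\rho(x)-\nabla\hf_{2\rho}(x')$. By \eqref{eq:omega},
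$0\le\hf_{2\rho}-\hf_\rho\le2\omega\rho$. Convexity then gives
\[
\langle g,v\rangle\ge\big(\hf_\rho(x)-\hf_\rho(x')\big)+\big(\hf_{2\rho}(x')-\hf_{2\rho}(x)\big)
\ge-2\omega\rho .
\]
Since $\|g\|\le2L$ and $h\Lambda\preceq\id$, the next difference satisfies
\[
\|v-h\Lambda v-hg\|^2\le\|v\|^2-2h\,v^\top\Lambda v+4h\omega\rho+2h^2\|\Lambda v\|^2+8h^2L^2
\le\|v\|^2+5h\omega\rho .
\]
Summing over the $m$ steps proves the claim.
\end{proof}

Next, we connect an approximate path to the exact one by a curve that is short uniformly in time.

\begin{lemma}\label{lem:anchor}
Let $\Gamma_0,\dots,\Gamma_{m-1}$ be nonexpansive, and let $x_{i+1}=\Gamma_i(x_i)$. Let $z$ be a path with
$z_0=x_0$ and $\|z-x\|_\infty\le r$. For $\alpha\in(0,1]$ define
\[
y_0^\alpha=x_0,\qquad y^\alpha_{i+1}=(1-\alpha)\Gamma_i(y_i^\alpha)+\alpha z_{i+1}.
\]
Then $y^1=z$ and $\|y^\alpha-x\|_\infty\le r\min(1,m\alpha)$. Moreover, for $0<\alpha'<\alpha$,
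\[
\|y^\alpha-y^{\alpha'}\|_\infty\le2r\cdot\frac{\alpha-\alpha'}{\alpha}.
\]
\end{lemma}

\begin{proof}
We have $\|y_{i+1}^\alpha-x_{i+1}\|\le(1-\alpha)\|y_i^\alpha-x_i\|+\alpha r$, which gives the first bound
by induction. In particular $\|z_{i+1}-\Gamma_i(y_i^{\alpha'})\|\le2r$. Now
\[
y^\alpha_{i+1}-y^{\alpha'}_{i+1}=(1-\alpha)\big(\Gamma_i(y_i^\alpha)-\Gamma_i(y_i^{\alpha'})\big)
+(\alpha-\alpha')\big(z_{i+1}-\Gamma_i(y_i^{\alpha'})\big).
\]
The right side has norm at most $(1-\alpha)\|y_i^\alpha-y_i^{\alpha'}\|+2r(\alpha-\alpha')$. A second
induction gives the last bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sim}]
\textit{Complexity.} There are $O(\log Q)$ values of $\rho$. For each of them the while loop runs
$O(\frac r\rho\log Q)$ times, and $\frac r\rho\le1+\sqrt{5\tau\omega/\eta}$. Each iteration uses one
round. The number of gradients to be estimated is $\poly(Q)$, regardless of how many estimators we average
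for each.

\textit{Tracking the Euler path.} We claim that each value of $\rho$ begins with
$\|z-x^\rho\|_\infty\le r$, and that each computed path is within $\zeta'$ of the path $y^\alpha$ of
Lemma~\ref{lem:anchor}. For the first value of $\rho$, omitting the gradient moves the path by at most
$\tau L\le\rho$, as required.

Consider an iteration that lowers $\alpha$ to $\alpha'$. Lemma~\ref{lem:anchor} gives
$\|y^\alpha-y^{\alpha'}\|_\infty\le\frac\rho2$. Suppose inductively that
$\|y_i-y_i^{\alpha'}\|\le i\zeta'/m$. Then
\[
\|y_i-\bar y_i\|\le\tfrac\rho2+2\zeta'\le\rho .
\]
The point $y_i$ does not depend on the fresh samples at index $i$, so Lemma~\ref{lem:resque} applies
conditionally on $y_i$ and $\bar y_i$. By the Chebyshev and Markov inequalities, $\poly(Q)$ estimators with
evaluation accuracy $1/\poly(Q)$ give $\nabla\hf_\rho(y_i)$ to within $\zeta'/\tau$. We choose these
polynomials so that the failure probabilities of all estimates sum to at most $\frac\zeta3$.
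Nonexpansiveness now gives $\|y_{i+1}-y_{i+1}^{\alpha'}\|\le(i+1)\zeta'/m$.

When the while loop ends, $\|y-x^\rho\|_\infty\le2\zeta'\le\frac\eta2$. With Lemma~\ref{lem:close}, this
proves the claim for the next value of $\rho$. The output is therefore within $\frac\zeta2$ of $x^\eta_m$.

\textit{Discretization.} Variation of constants in \eqref{eq:sde} gives
\begin{equation}\label{eq:moments}
(\E\|X_t\|^4)^{1/4}\le(\E\|X_0\|^4)^{1/4}+tL+O(\sqrt{dt}).
\end{equation}
Hence $\E\|X_t-X_{ih}\|\le\sqrt h\cdot\poly(Q)$ for $t\in[ih,(i+1)h]$, with a polynomial that does not
depend on $m$. By nonexpansiveness,
\[
\|X_{(i+1)h}-x^\eta_{i+1}\|\le\|X_{ih}-x^\eta_i\|
+\Big(1+\frac L\eta\Big)\int_{ih}^{(i+1)h}\|X_t-X_{ih}\|\,\dd t .
\]
Summing and applying Markov's inequality, for large $m$ we have $\|X_\tau-x^\eta_m\|\le\frac\zeta2$ except
with probability $\frac\zeta3$. Finally, except with probability $\frac\zeta3$, all Gaussian vectors drawn
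by the algorithm have norm at most $\poly(Q)$. On these events, so do all queried points.
\end{proof}

\section{Parallel sampling and volume estimation}\label{sec:sampling}

Section~\ref{ssec:prelim} defines the invariant that we maintain and states the guarantee for one phase.
Sections~\ref{ssec:energy} and~\ref{ssec:converge} analyze a phase that uses exact diffusions.
Section~\ref{ssec:update} restores the invariant and accounts for simulation errors.
Section~\ref{ssec:main} proves the main theorems.

\subsection{Preliminaries}\label{ssec:prelim}

Let $w=12\chi$, where $\chi$ is from Fact~\ref{fact:gauge}.

\begin{definition}[Frame]\label{def:frame}
Let $K$ be a convex body with uniform distribution $\pi$. A \emph{$D$-frame} for $K$ consists of an affine
coordinate system, a point $c$ in the interior of $K$, and a log-concave density $\mu$, such that in these
coordinates
\[
\E\|G\|_{K-c}\le w,\qquad M(\mu)\preceq4\id,\qquad W_2(\mu,\pi)\le D .
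\]
\end{definition}

The algorithm knows the coordinates, $c$, and $D$. It accesses $\mu$ only through samples.

Fix a $D$-frame with $1\le D\le20d$, and work in its coordinates. Let $\ell\ge C\log d$ be an integer,
where $C$ is a sufficiently large universal constant. Thus $\psi^2,w\le\ell$, and each of the fixed
polynomials in $d\ell$ below is at most $e^\ell$. Set
\begin{equation}\label{eq:params}
\Delta=\frac{D}{\ell^3},\qquad T=\ell^3D,\qquad\lambda=2d\ell^3,\qquad\omega=\lambda w,\qquad
\eta=\frac\Delta\omega,\qquad n=\ell^2 .
\end{equation}
Note that $D^2/T=\Delta$. Our penalty and its smoothing are
\[
f(x)=\lambda\big(\|x-c\|_{K-c}-1\big)_+,\qquad F=\hf_\eta .
\]
For $\Lambda$ in the set $\cS=\{\Lambda:0\preceq\Lambda\preceq\frac1T\id\}$, define
\[
q_\Lambda(x)=\tfrac12x^\top\Lambda x,\qquad Z_\Lambda=\int e^{-F-q_\Lambda},\qquad
\nu_\Lambda=Z_\Lambda^{-1}e^{-F-q_\Lambda}.
\]
Finally, let $\phi(t)=(\sqrt t-4)_+^2$ for $t\ge0$. This function is convex, and its derivative
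$\phi'(t)=(1-4/\sqrt t)_+$ is $1$-Lipschitz with values in $[0,1]$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\mathsf{Phase}$}\label{alg:phase}
\textbf{Input:} a $D$-frame and $N+N_0$ independent samples from $\mu$\;
Split $N_0$ of the points into $n+1$ equal batches, and set $\Lambda_0\gets0$\;
\For{$k=0,\dots,2n-1$}{
  \If{$1\le k\le n$}{
    $\widehat M\gets$ the empirical second moment matrix of batch $k$\;
    $\Lambda_k\gets\frac1T\phi'(\widehat M)$, and discard batch $k$\;
  }
  \lIf{$k>n$}{$\Lambda_k\gets\Lambda_n$}
  In parallel, replace each remaining point $x$ by
  $\mathsf{Simulate}(f,\Lambda_k,\eta,\frac T2,e^{-6\ell},x)$\;
}
Add independent $\Nor(0,e^{-6\ell}\id)$ noise to each remaining point\;
$\widehat u,\widehat\Sigma\gets$ the empirical mean and covariance of batch $n+1$\;
\Return $\Lambda_n$, the coordinates $x\mapsto\widehat\Sigma^{-1/2}(x-\widehat u)$, the point
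$c'=c+\frac14(\widehat u-c)$, and the $N$ points outside the batches\;
\end{algorithm}

\begin{proposition}[One phase]\label{prop:phase}
Let $\delta\in(0,1)$. For a suitable $N_0=\poly(d\ell/\delta)$, independent of $N$,
Algorithm~\ref{alg:phase} has query depth $d\ell^{O(1)}$ and uses $(N+N_0)e^{O(\ell)}$ queries and work.
Up to total variation error $\delta+(N+N_0)e^{-\ell}$, its output satisfies the following.
\begin{enumerate}
\item The new coordinates, $c'$, and $\nu=\nu_{\Lambda_n}$ form a $\frac D2$-frame for $K$. Moreover,
$\E_\pi q_{\Lambda_n}\le5\Delta$.
\item Conditionally on $\Lambda_n$ and the new frame, the $N$ points are independent samples from $\nu$.
\end{enumerate}
\end{proposition}

Given $\Lambda_0,\Lambda_1,\ldots\in\cS$, we define the \emph{ideal laws} $\mu_k$ as follows. We set
$\mu_0=\mu$. We obtain $\mu_{k+1}$ from $\mu_k$ by running the exact Langevin diffusion for
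$F+q_{\Lambda_k}$ for time $\frac T2$. We begin with some elementary bounds.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item $\|v\|_{K-c}\le3w\|v\|$ for all $v$. The function $f$ is convex and $3\omega$-Lipschitz, and it
satisfies \eqref{eq:omega}.
\item $0\le F\le\Delta$ on $K$, and $Z_\Lambda\le e^\Delta\vol(K)$ for all $\Lambda\in\cS$.
\item There is $B=\poly(d\ell)$ such that $K\subseteq\ball(B)$, and $\E\|X\|^2,\E\|X\|^4\le B$ under $\pi$,
under every $\nu_\Lambda$, and under every $\mu_k$ with $k\le2n$. The maps $\Lambda\mapsto\log Z_\Lambda$
and $\Lambda\mapsto M(\nu_\Lambda)$ are $B$-Lipschitz on $\cS$ in the Frobenius norm.
\end{enumerate}
\end{lemma}

\begin{proof}
The gauge is a supremum of linear functions $\langle p,\cdot\rangle$. Each of them satisfies
$\|p\|/\sqrt{2\pi}=\E\langle p,G\rangle_+\le w$, which gives the Lipschitz bounds. Subadditivity gives
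$f(x+\rho G)\le f(x)+\lambda\rho\|G\|_{K-c}$, and hence \eqref{eq:omega}.

On $K$ we have $f=0$, so $F\le\omega\eta=\Delta$. The set $\{f\le s\}$ has volume
$(1+s/\lambda)^d\vol(K)$. Since $d/\lambda=\frac1{2\ell^3}$ and $\Delta\ge\ell^{-3}$,
\[
Z_\Lambda\le\int e^{-f}=\vol(K)\int_0^\infty e^{-s}\Big(1+\frac s\lambda\Big)^d\dd s
\le\frac{\vol(K)}{1-d/\lambda}\le e^\Delta\vol(K).
\]

The frame conditions give $M(\pi)\preceq(2+D)^2\id$, so $K\subseteq\ball(O(d^2))$ by
Fact~\ref{fact:borell}. Let $V=F+q_\Lambda$. Convexity and integration by parts show that, for every $y$,
\begin{equation}\label{eq:virial}
\E_{\nu_\Lambda}V\le V(y)+\E_{\nu_\Lambda}\langle\nabla V(X),X-y\rangle=V(y)+d .
\end{equation}
Take $y=c$, and use $V(x)\ge\lambda(\|x-c\|/\diam(K)-1)$. This gives
$\E_{\nu_\Lambda}\|X\|\le\poly(d\ell)$. Fact~\ref{fact:borell} then bounds the higher moments of
$\nu_\Lambda$ and of $\mu_0$, and \eqref{eq:moments} bounds those of $\mu_k$. Finally, the derivatives of
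$\log Z_\Lambda$ and $M(\nu_\Lambda)$ in a direction $H$ are $-\frac12\E X^\top HX$ and
$-\frac12\Cov(XX^\top,X^\top HX)$. Both have norm at most $B\|H\|_{\rm F}$.
\end{proof}

\subsection{The penalized free energy}\label{ssec:energy}

For a density $\sigma$ with finite second moment, define
\[
\cF(\sigma)=\E_\sigma F+\int\sigma\log\sigma+\log\vol(K),\qquad
\cP(\sigma)=\frac1{2T}\tr\phi(M(\sigma)),\qquad\cJ=\cF+\cP .
\]
By the second part of Lemma~\ref{lem:basic} and the Gibbs variational principle,
\begin{equation}\label{eq:Fbounds}
\cF(\pi)\le\Delta,\qquad\cJ(\sigma)\ge\cF(\sigma)\ge-\Delta\quad\text{for all }\sigma .
\end{equation}
Let $\Lambda(\sigma)=\frac1T\phi'(M(\sigma))\in\cS$. The linearization of $\cP$ at $\sigma_0$ is
\[
\cP_{\sigma_0}(\sigma)=\cP(\sigma_0)+\E_\sigma q_{\Lambda(\sigma_0)}-\E_{\sigma_0}q_{\Lambda(\sigma_0)} .
\]

\begin{lemma}\label{lem:smooth}
We have $\cP_{\sigma_0}(\sigma)\le\cP(\sigma)\le\cP_{\sigma_0}(\sigma)+\frac1{2T}W_2^2(\sigma,\sigma_0)$.
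\end{lemma}

\begin{proof}
The first inequality holds because $M\mapsto\tr\phi(M)$ is convex, with gradient $\phi'(M)$.

For the second, let $(X_0,X)$ be an optimal coupling of $\sigma_0$ and $\sigma$. Put
$A=\phi'(M(\sigma_0))$ and $Y=(\id-A)X_0$. Diagonalizing $M(\sigma_0)$ shows that
$\E YY^\top\preceq16\id$ and $\E\|AX_0\|^2=\tr\phi(M(\sigma_0))$. If $v$ is a unit eigenvector of
$M(\sigma)$ with eigenvalue $s^2$, the triangle inequality in $L^2$ gives
$\E\langle v,X-Y\rangle^2\ge(s-4)_+^2$. Summing over an eigenbasis,
\[
\tr\phi(M(\sigma))\le\E\|X-Y\|^2
=\tr\phi(M(\sigma_0))+2\E\langle AX_0,X-X_0\rangle+W_2^2(\sigma,\sigma_0).
\]
Since $A\succeq0$, we have $2\langle AX_0,X-X_0\rangle\le X^\top AX-X_0^\top AX_0$. Dividing by $2T$
finishes the proof.
\end{proof}

Next, we show that $\cJ$ is minimized by some $\nu_\Lambda$ whose quadratic term is small on average
over $K$.

\begin{lemma}\label{lem:minimizer}
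There is $\Lambda_\star\in\cS$ such that $\nu_\star=\nu_{\Lambda_\star}$ satisfies
$\Lambda(\nu_\star)=\Lambda_\star$. Moreover,
\[
\cJ(\sigma)-\cJ(\nu_\star)\ge\KL(\sigma\|\nu_\star)\ \text{ for all }\sigma,\qquad\text{and}\qquad
\E_\pi q_{\Lambda_\star}\le4\Delta .
\]
\end{lemma}

\begin{proof}
The map $\Lambda\mapsto\Lambda(\nu_\Lambda)$ is continuous on the compact convex set $\cS$, so it has a
fixed point by Brouwer's theorem. The functional $\cF+\cP_{\nu_\star}$ differs from
$\KL(\cdot\|\nu_\star)$ by a constant. Evaluating at $\nu_\star$ identifies the constant:
\begin{equation}\label{eq:identity}
\cF(\sigma)+\cP_{\nu_\star}(\sigma)=\cJ(\nu_\star)+\KL(\sigma\|\nu_\star).
\end{equation}
The first inequality now follows from Lemma~\ref{lem:smooth}.

Let $s_1^2,\dots,s_d^2$ be the eigenvalues of $M(\nu_\star)$. Using $(s-4)_+\ge4\phi'(s^2)$,
\[
\cP(\nu_\star)-\E_{\nu_\star}q_{\Lambda_\star}=\frac1{2T}\sum_i\big((s_i-4)_+^2-s_i(s_i-4)_+\big)
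=-\frac2T\sum_i(s_i-4)_+\le-8\tr\Lambda_\star .
\]
Hence \eqref{eq:identity} at $\sigma=\pi$, together with \eqref{eq:Fbounds}, gives
\[
8\tr\Lambda_\star\le2\Delta+\E_\pi q_{\Lambda_\star}.
\]
On the other hand, let $(X,Y)$ be an optimal coupling of $\pi$ and $\mu$. The frame conditions give
\[
\E_\pi q_{\Lambda_\star}\le2\E q_{\Lambda_\star}(Y)+2\E q_{\Lambda_\star}(X-Y)
\le4\tr\Lambda_\star+\frac{D^2}T=4\tr\Lambda_\star+\Delta .
\]
The last two displays imply $4\tr\Lambda_\star\le3\Delta$, and therefore
$\E_\pi q_{\Lambda_\star}\le4\Delta$.
\end{proof}

\subsection{Convergence of the ideal laws}\label{ssec:converge}

The first $n$ iterations of Algorithm~\ref{alg:phase} approximate $\Lambda_\star$. The last $n$ keep the
matrix fixed. As a result, the final law is extremely close to a log-concave density, although the matrix
itself is only polynomially accurate.

\begin{lemma}\label{lem:converge}
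There is $\beta=1/\poly(d\ell)$ for which the following holds. Suppose $\Lambda_0=0$,
$\|\Lambda_k-\Lambda(\mu_k)\|_{\rm F}\le\beta$ for $1\le k\le n$, and $\Lambda_k=\Lambda_n$ for $k>n$.
Then $\nu=\nu_{\Lambda_n}$ satisfies
\[
\E_\pi q_{\Lambda_n}\le5\Delta,\qquad\KL(\mu_{2n}\|\nu)\le e^{-4\ell}.
\]
\end{lemma}

\begin{proof}
Write $\cJ_k=\cF+\cP_{\mu_k}$, $e_k=\cJ(\mu_k)-\cJ(\nu_\star)$, and $r_k=W_2(\mu_k,\nu_\star)$. We apply
Fact~\ref{fact:langevin} with $t=\frac T2$, and then replace $\Lambda_k$ by $\Lambda(\mu_k)$. For $k<n$
and any $\sigma$ with $\E_\sigma\|X\|^2\le B$, this gives
\begin{equation}\label{eq:evi}
\cJ_k(\mu_{k+1})\le\cJ_k(\sigma)+\frac{W_2^2(\mu_k,\sigma)-W_2^2(\mu_{k+1},\sigma)}T+\beta B .
\end{equation}

\textit{Initial error.} Since $M(\mu_0)\preceq4\id$, we have $\Lambda(\mu_0)=0$ and $\cP_{\mu_0}=0$. So for
$k=0$, \eqref{eq:evi} holds without its last term. Taking $\sigma=\pi$ gives
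\[
\cF(\mu_1)+\tfrac1TW_2^2(\mu_1,\pi)\le2\Delta .
\]
By \eqref{eq:Fbounds}, $W_2^2(\mu_1,\pi)\le3D^2$, and so $W_2^2(\mu_1,\mu_0)\le8D^2$.
Lemma~\ref{lem:smooth} gives $\cP(\mu_1)\le4\Delta$. Hence $e_1\le7\Delta$.

\textit{Descent.} Take $\sigma=\mu_k$ in \eqref{eq:evi}:
\[
0\le\tfrac1TW_2^2(\mu_{k+1},\mu_k)\le\cJ(\mu_k)-\cJ_k(\mu_{k+1})+\beta B .
\]
With the upper bound in Lemma~\ref{lem:smooth}, this implies
\begin{equation}\label{eq:descent}
\cJ(\mu_{k+1})\le\tfrac12\cJ(\mu_k)+\tfrac12\cJ_k(\mu_{k+1})+\tfrac12\beta B\le\cJ(\mu_k)+\beta B .
\end{equation}
For small enough $\beta$, we conclude that $e_k\le8\Delta$ for $1\le k\le n$. Next take $\sigma=\nu_\star$
in \eqref{eq:evi}, use $\cJ_k(\nu_\star)\le\cJ(\nu_\star)$, and substitute into the first inequality of
\eqref{eq:descent}. For the potential $\Phi_k=e_k+\frac{r_k^2}{2T}$, we obtain
\begin{equation}\label{eq:potential}
\Phi_{k+1}\le\Phi_k-\tfrac12e_k+\beta B .
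\end{equation}

\textit{Linear convergence.} Let $\Pi$ project onto the eigenspaces of $M(\nu_\star)$ with eigenvalue at
most $64$. On the other eigenspaces $\Lambda_\star$ is at least $\frac1{2T}$, so
\begin{equation}\label{eq:split}
\Lambda_\star+\tfrac1T\Pi\succeq\tfrac1{2T}\id,\qquad\Pi M(\nu_\star)\Pi\preceq64\id .
\end{equation}
By Facts~\ref{fact:kls} and~\ref{fact:langevin}, $\CP(\mu_k)\le b^2:=4\psi^2+2nT$ for all $k\le2n$. Since
$\psi^2\le\ell$, $n=\ell^2$, and $T\ge\ell^3$,
\begin{equation}\label{eq:small}
\psi^2+\psi b+8\psi^2\Delta=O(T).
\end{equation}
For $1\le k\le n$, the density $\mu_k$ is positive, and Lemma~\ref{lem:minimizer} gives
$\KL(\mu_k\|\nu_\star)\le e_k\le8\Delta$. Lemma~\ref{lem:growth} then shows that $r_k^2=O(Te_k)$. Thus
$\Phi_k=O(e_k)$, and \eqref{eq:potential} becomes $\Phi_{k+1}\le(1-\Omega(1))\Phi_k+\beta B$. It follows
that
\[
\Phi_n=O\big(\Delta e^{-\Omega(\ell^2)}+\beta B\big)=O(\beta B).
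\]

\textit{The final matrix.} Cauchy--Schwarz gives $\|M(\mu_n)-M(\nu_\star)\|_{\rm F}\le2\sqrt B\,r_n$. A
$1$-Lipschitz scalar function is also $1$-Lipschitz on symmetric matrices in the Frobenius norm. Hence
$\|\Lambda_n-\Lambda_\star\|_{\rm F}\le\sqrt\beta\cdot\poly(d\ell)$, with a polynomial that does not depend
on $\beta$. Take $\beta$ to be a sufficiently small inverse polynomial. The third part of
Lemma~\ref{lem:basic}, Lemma~\ref{lem:minimizer}, and \eqref{eq:split} then give
\[
\E_\pi q_{\Lambda_n}\le5\Delta,\qquad\KL(\mu_n\|\nu)\le\Delta,\qquad
\Lambda_n+\tfrac1T\Pi\succeq\tfrac1{4T}\id,\qquad\Pi M(\nu)\Pi\preceq100\id .
\]

\textit{The last $n$ iterations.} For $k\ge n$, let $a_k=\KL(\mu_k\|\nu)$ and
$v_k=\frac1TW_2^2(\mu_k,\nu)$. The diffusion now preserves $\nu$, so $a_k\le a_n\le\Delta$.
Lemma~\ref{lem:growth} and \eqref{eq:small} give $v_k=O(a_k)$. Fact~\ref{fact:langevin} with $\sigma=\nu$
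gives $a_{k+1}+v_{k+1}\le v_k$. So $v_k$ decays geometrically, and
$a_{2n}\le v_{2n-1}=O(\Delta e^{-\Omega(\ell^2)})\le e^{-4\ell}$.
\end{proof}

\subsection{Updating the frame}\label{ssec:update}

\begin{lemma}\label{lem:update}
Let $\Lambda\in\cS$ satisfy $\E_\pi q_\Lambda\le5\Delta$, and let $\nu=\nu_\Lambda$ have mean $u$ and
covariance $\Sigma$. Suppose
\begin{equation}\label{eq:estimates}
\tfrac12\Sigma\preceq\widehat\Sigma\preceq2\Sigma,\qquad
\|\widehat\Sigma^{-1/2}(\widehat u-u)\|\le1,\qquad\|\widehat u-u\|\le\tfrac1{3w}.
\end{equation}
Then the coordinates $x\mapsto\widehat\Sigma^{-1/2}(x-\widehat u)$, the point
$c'=c+\frac14(\widehat u-c)$, and $\nu$ form a $\frac D2$-frame for $K$.
\end{lemma}

\begin{proof}
\textit{Second moment.} In the new coordinates, $\nu$ has covariance at most $2\id$ and mean of norm at
most $1$. So $M(\nu)\preceq3\id$.

\textit{Distance.} By the second part of Lemma~\ref{lem:basic},
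\[
\KL(\pi\|\nu)=\E_\pi F+\E_\pi q_\Lambda+\log\frac{Z_\Lambda}{\vol(K)}\le7\Delta .
\]
Relative entropy does not depend on the coordinates, so we may apply Lemma~\ref{lem:lc} in the new ones.
Using $\psi^2\le\ell$ and $D\ge1$, we get
$W_2(\pi,\nu)=O(\sqrt D/\ell+D/\ell^2)\le\frac D2$.

\textit{Gauge.} We compute in the old coordinates. Averaging \eqref{eq:virial} over $y\sim\pi$ gives
$\E_\nu f\le6\Delta+d\le\lambda$. Let $g(x)=\max(1,\|x-c\|_{K-c})=1+f(x)/\lambda$. Then $\E_\nu g\le2$,
and $\|u-c\|_{K-c}\le2$ by Jensen's inequality. The first part of Lemma~\ref{lem:basic} gives
$\|\widehat u-u\|_{K-c}\le1$. Hence $\|c'-c\|_{K-c}\le\frac34$, and $c'$ lies in the interior of $K$.

For any $x$, let $t=\frac1{4g(x)}\le\frac14$. Then
\[
c'+t(x-u)-c=\big(\tfrac14-t\big)(u-c)+t(x-c)+\tfrac14(\widehat u-u).
\]
The right side has gauge at most $\frac12+\frac14+\frac14=1$, so $c'+t(x-u)\in K$. In other words,
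$\|x-u\|_{K-c'}\le4g(x)$, and therefore $\E_\nu\|X-u\|_{K-c'}\le8$. The expectation of a convex function of
a centered Gaussian is monotone in the covariance. So Fact~\ref{fact:gauge} gives
\[
\E\|\widehat\Sigma^{1/2}G\|_{K-c'}\le\sqrt2\,\E\|\Sigma^{1/2}G\|_{K-c'}\le8\sqrt2\chi\le w .
\]
This is the first condition of Definition~\ref{def:frame} in the new coordinates.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phase}]
\textit{Complexity.} We apply Proposition~\ref{prop:sim} with $L=3\omega$, $\tau=\frac T2$, and
$Q=e^{10\ell}$. A call aborts and returns an arbitrary point if its input or one of its queries exceeds
the allowed norm. By \eqref{eq:params},
\[
\sqrt{\frac{\tau\omega}\eta}\le\omega\sqrt{\frac T\Delta}=\omega\ell^3=2d\ell^6w .
\]
Since $0\le\|x-c\|_{K-c}\le3w\|x-c\|$, bisection evaluates $f(x)$ to the required accuracy with $O(\ell)$
rounds of membership queries. There are $2\ell^2$ iterations, so the depth is $d\ell^{O(1)}$. Each point
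costs $e^{O(\ell)}$ queries and work.

\textit{Simulation error.} Pair each point with an ideal point. The ideal point has the same starting
position, and follows the exact diffusions with the same Brownian motion and the same matrices
$\Lambda_k$. Two solutions of \eqref{eq:sde} with a common Brownian motion never move apart, by convexity.
So the errors of successive calls add up. By Markov's inequality and Lemma~\ref{lem:basic}, an ideal point
has norm above $Q-1$ at a given iteration with probability at most $e^{-6\ell}$. Hence, except with
probability $e^{-5\ell}$, a given point stays within $e^{-5\ell}$ of its ideal point throughout the loop.

\textit{Estimating the matrices.} The matrices $\Lambda_0,\dots,\Lambda_{k-1}$ are determined by batches
$1,\dots,k-1$ and the randomness used to move them. Condition on all of this. The ideal points of batch
$k$ are then independent samples from $\mu_k$, and they have fourth moment at most $B$. By Chebyshev's
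inequality, batches of size $\poly(d\ell/\delta)$ ensure $\|\widehat M-M(\mu_k)\|_{\rm F}\le\beta$ for all
$1\le k\le n$. The failure probability is at most $\frac\delta2$, plus $e^{-5\ell}$ for each point in
these batches. Since $\phi'$ is $1$-Lipschitz and $T\ge1$, the hypothesis of Lemma~\ref{lem:converge} then
holds.

\textit{The law of the remaining points.} Condition on the first $n$ batches, and suppose that this
hypothesis holds. The remaining points are independent. After the noise is added, each of them has law
within total variation $O(e^{-2\ell})\le e^{-\ell}$ of $\nu$, by the following three comparisons.
\begin{enumerate}
\item The noise has standard deviation $e^{-3\ell}$, so replacing the point by its ideal point costs
$O(e^{-2\ell})$.
\item By Lemma~\ref{lem:converge} and Pinsker's inequality, replacing $\mu_{2n}$ by $\nu$ costs at most
$e^{-2\ell}$.
\item Translating $\nu$ by $v$ changes it by at most $\E_\nu|\langle\nabla\log\nu,v\rangle|$. So removing
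the noise costs at most $e^{-3\ell}\E_\nu\|\nabla\log\nu\|\le e^{-3\ell}(3\omega+\sqrt B)\le e^{-2\ell}$.
\end{enumerate}
We may therefore treat these points as exact independent samples from $\nu$, at a cost of $e^{-\ell}$ each.

\textit{The new frame.} The Hessian of $-\log\nu$ is at most $(1+3\omega/\eta)\id$. By the Cram\'er--Rao
inequality, $\Sigma\succeq(1+3\omega/\eta)^{-1}\id$. So \eqref{eq:estimates} follows from estimating the
first two moments of $\nu$ to additive accuracy $1/\poly(d\ell)$. By Chebyshev's inequality, the last batch
achieves this except with probability $\frac\delta2$. Lemma~\ref{lem:update} now gives the new frame. The
$N$ returned points are independent of the last batch, which completes the proof.
\end{proof}

\subsection{Main results}\label{ssec:main}

\begin{theorem}[Parallel sampling]\label{thm:sampling}
In the setting of Problem~\ref{prob:main}, there is an algorithm whose output is within total variation
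$\eps$ of the uniform distribution on $K$. It has query depth
\[
d\log R\cdot\log^{O(1)}\Big(\frac{d\log R}\eps\Big),
\]
and uses $\poly(d,\log R,\eps^{-1})$ membership queries and work.
\end{theorem}

\begin{proof}
In the original coordinates, let $K_j=K\cap\ball(2^j)$ for $0\le j\le\lceil\log_2R\rceil$. We construct a
$1$-frame for each $K_j$ in turn.

\textit{Initialization.} For $K_0=\ball(1)$, take $c=0$, let $\mu$ be uniform on $K_0$, and scale the
coordinates by $\sqrt{d+2}$. This is a $1$-frame, and we can sample $\mu$ without queries.

\textit{Growing the body.} We claim that a $1$-frame for $K_j$ is a $20d$-frame for $K_{j+1}$. Enlarging
the body only decreases the gauge, so it remains to bound the distance. In the frame, the uniform
distribution on $K_j$ has second moment at most $9\id$. Fact~\ref{fact:borell} gives
$\diam(K_j)\le6(d+1)$. In the original coordinates $K_j\subseteq K_{j+1}\subseteq2K_j$, so in the frame
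$\diam(K_{j+1})\le12(d+1)$. The distance from $\mu$ to the uniform distribution on $K_{j+1}$ is therefore
at most $1+12(d+1)\le20d$. Now $O(\log d)$ applications of Proposition~\ref{prop:phase} give a $1$-frame
for $K_{j+1}$.

\textit{Rejection sampling.} Once we have a $1$-frame for $K$, we run one more phase with $D=1$, so that
$\Delta=\ell^{-3}$. We keep the coordinates in which this phase began. It returns samples from
$\nu=e^{-V}/Z$, where $V=F+q_{\Lambda_n}$ and $Z\le2\vol(K)$. The function $\sqrt{q_{\Lambda_n}}$ is a
seminorm, and $\E_\pi q_{\Lambda_n}\le5\ell^{-3}$. Since $F\le\frac12$ on $K$, Fact~\ref{fact:borell}
gives
\[
\Pr_\pi[V>1]\le\Pr_\pi\big[q_{\Lambda_n}>\tfrac12\big]\le2e^{-\Omega(\ell^{3/2})}\le e^{-\ell}.
\]
Accept a sample $x$ with probability $\mathbf 1_K(x)\min(1,e^{V(x)-1})$. The accepted density is
proportional to $\mathbf 1_K\min(e^{-V},e^{-1})$, which is within total variation $O(e^{-\ell})$ of $\pi$.
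The acceptance probability is at least $\frac{1-e^{-\ell}}{2e}\ge\frac16$. We test $6\ell$ samples and
return the first one accepted; all are rejected with probability at most $e^{-\ell}$. One round of
$e^{O(\ell)}$ evaluations of $f$ estimates $F$ at these samples with expected error $e^{-2\ell}$. Using the
estimates changes the output law by $O(e^{-\ell})$.

\textit{Parameters.} There are $S=O(\log d\log R)$ phases. Set $\delta=\frac\eps{4S}$, and start with
$N_{\rm tot}=SN_0+6\ell$ points. The total variation error is at most
\[
S\delta+SN_{\rm tot}e^{-\ell}+O(e^{-\ell}).
\]
Since $N_{\rm tot}=\poly(d\ell S/\eps)$, this is at most $\eps$ when $\ell$ is a sufficiently large
constant multiple of $\log(\frac{d\log R}\eps)$. By Proposition~\ref{prop:phase}, the depth is
$Sd\ell^{O(1)}$, and the queries and work are bounded by $SN_{\rm tot}e^{O(\ell)}$.
\end{proof}

Theorem~\ref{thm:sampling} needs no warm start. All factors in the telescoping product of \cite{DFK91} can
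therefore be estimated at the same time.

\begin{theorem}[Parallel volume estimation and rounding]\label{thm:volume}
In the setting of Problem~\ref{prob:main}, there is an algorithm that, with probability at least
$\frac9{10}$, returns both of the following.
\begin{enumerate}
\item A number in $(1\pm\eps)\vol(K)$.
\item An affine map under which the uniform distribution on $K$ has mean of norm at most $\frac12$, and
covariance between $\frac12\id$ and $2\id$.
\end{enumerate}
Its query depth, number of queries, and work obey the bounds of Theorem~\ref{thm:sampling}.
\end{theorem}

\begin{proof}
Let $m=\lceil d\log_2R\rceil$ and $K^{(i)}=K\cap\ball(2^{i/d})$. Since
$K^{(i)}\subseteq2^{1/d}K^{(i-1)}$, the ratios $p_i=\vol(K^{(i-1)})/\vol(K^{(i)})$ lie in $[\frac12,1]$.
Moreover,
\[
\vol(K)=\vol(\ball(1))\prod_{i=1}^mp_i^{-1}.
\]
For each $i$, run $O(m^2\eps^{-2}\log m)$ independent copies of Theorem~\ref{thm:sampling} on $K^{(i)}$,
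with accuracy $\frac\eps{20m}$. Estimate $p_i$ by the fraction of outputs in $K^{(i-1)}$. By Hoeffding's
inequality, with probability at least $\frac{19}{20}$ every estimate has additive error at most
$\frac\eps{10m}$. Each then has relative error at most $\frac\eps{5m}$, so the product has relative error
at most $\eps$.

For the second claim, Fact~\ref{fact:borell} and Chebyshev's inequality show that the empirical mean and
covariance of $\poly(d)$ uniform samples give the required map with probability at least $\frac{39}{40}$.
Indeed, the claim is affine invariant, so it suffices to check it in isotropic position. We draw these
samples using Theorem~\ref{thm:sampling}, with accuracy $1/\poly(d)$ chosen to add at most $\frac1{40}$ to
the failure probability. All copies of the sampler in this proof run in parallel.
\end{proof}

\appendix
\section{Helper facts}\label{app:facts}

A Poincar\'e inequality for $\nu$ alone does not bound $W_2(\mu,\nu)$ in terms of $\KL(\mu\|\nu)$, because
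$\mu$ may put a little mass very far away. The next lemma rules this out when $\mu$ also satisfies a
Poincar\'e inequality. Related bounds in terms of the variance of the density appear in \cite{Liu20}.

\begin{lemma}\label{lem:twosided}
Let $\mu,\nu$ be densities with finite second moments, each positive on the interior of a convex support.
If $\CP(\nu)\le a^2$, $\CP(\mu)\le b^2$, and $\KL(\mu\|\nu)\le k$, then
\[
W_2^2(\mu,\nu)=O\big(a(a+b)k+a^2k^2\big).
\]
\end{lemma}

\begin{proof}
Write $W=W_2(\mu,\nu)$. By Brenier's theorem, there is a convex $\varphi$ such that $\nabla\varphi$
transports $\mu$ optimally to $\nu$, and $\nabla\varphi^*$ transports $\nu$ optimally to $\mu$. Define
\[
g_1(x)=\|x\|^2-2\varphi(x),\qquad g_2(y)=\|y\|^2-2\varphi^*(y).
\]
These functions are locally Lipschitz in the interiors of the two supports. They satisfy
\[
g_1(x)+g_2(y)\le\|x-y\|^2,\qquad\E_\mu g_1+\E_\nu g_2=W^2,\qquad
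\E_\mu\|\nabla g_1\|^2=\E_\nu\|\nabla g_2\|^2=4W^2 .
\]
Let $(X,Y)$ be the coupling from the first part of Fact~\ref{fact:transport}, and let $H=g_1(X)+g_2(Y)$.
Then $\E H=W^2$. The two Poincar\'e inequalities give $\sqrt{\Var H}\le2(a+b)W$.

Set $r=a+b+2C_0ak$, and let $\mathcal E$ be the event that $\|X-Y\|>r$. Since $r\ge a$,
Fact~\ref{fact:transport} implies
\[
\Pr[\mathcal E]\le\frac{C_0ak}r\le\frac12,\qquad
\E\big[\|X-Y\|^2\mathbf 1_{\mathcal E^c}\big]\le C_0ark .
\]
We split $\E H$ according to $\mathcal E$, and apply Cauchy--Schwarz together with $a+b\le r$:
\[
W^2=\E[H\mathbf 1_{\mathcal E^c}]+W^2\Pr[\mathcal E]+\E[(H-W^2)\mathbf 1_{\mathcal E}]
\le C_0ark+\frac{W^2}2+2W\sqrt{C_0ark}.
\]
Solving this quadratic inequality gives $W^2=O(ark)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lc}]
Let $W=W_2(\mu,\nu)$. The standard deviation of $\mu$ in any direction is at most $2+W$. By
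Fact~\ref{fact:kls}, we may apply Lemma~\ref{lem:twosided} with $a=2\psi$ and $b=\psi(2+W)$. This gives
$W^2=O(\psi^2(k+Wk+k^2))$, which implies the claim.
\end{proof}

The last proof conditions on a Gaussian observation, as in stochastic localization \cite{Eld13} and the
proximal sampler \cite{LST21}.

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Given $X$, let $Y=\Pi(X+\sqrt T\,G)$, with $G$ independent of $X$. When $X\sim\mu$, write $\mu^Y$ for the
law of $Y$, and $\mu_y$ for the law of $X$ given $Y=y$. Define $\nu^Y$ and $\nu_y$ in the same way. Then
\[
\nu_y(x)\propto\nu(x)\exp\Big(-\frac{\|\Pi x-y\|^2}{2T}\Big),
\]
so $-\log\nu_y$ is $\frac1{4T}$-strongly convex. Let $\widetilde\mu=\E_{y\sim\mu^Y}\nu_y$. The second part
of Fact~\ref{fact:transport} and the chain rule for relative entropy give
\[
W_2^2(\mu,\widetilde\mu)\le\E_{y\sim\mu^Y}W_2^2(\mu_y,\nu_y)
\le8T\,\E_{y\sim\mu^Y}\KL(\mu_y\|\nu_y)\le8Tk .
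\]
Next, $\nabla\log(\nu_y/\nu_{y'})=(y-y')/T$, so the same fact gives $W_2(\nu_y,\nu_{y'})\le4\|y-y'\|$. Let
$\mu^\Pi$ and $\nu^\Pi$ be the marginals on the range of $\Pi$. Then
\[
W_2(\widetilde\mu,\nu)\le4W_2(\mu^Y,\nu^Y)\le4W_2(\mu^\Pi,\nu^\Pi).
\]
Taking marginals increases neither relative entropy nor the Poincar\'e constant. The marginal $\nu^\Pi$ is
log-concave with covariance at most $100\id$, so $\CP(\nu^\Pi)\le100\psi^2$ by Fact~\ref{fact:kls}.
Lemma~\ref{lem:twosided} now gives $W_2^2(\mu^\Pi,\nu^\Pi)=O((\psi^2+\psi b)k+\psi^2k^2)$; if $\Pi=0$, this
distance is zero. The triangle inequality completes the proof.
\end{proof}

\end{document}
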